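\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\sa{{\sf{A}}}
\def\kz{{\tt{KZ}}}
\def\CO{{\mathcal{O}}}
\def\tCO{{\tilde{\CO}}}
\def\CH{{\mathcal{H}}}
\def\BC{{\mathbf{C}}}
\def\BZ{{\mathbf{Z}}}
\def\iso{\buildrel \sim\over\to}
\def\tor{_{\operatorname{tor}}}
\def\opp{{\operatorname{opp}}}
\def\mMod{\operatorname{\!-mod}\nolimits}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}{Hypothesis}

\begin{document}
\title{On the category $\CO$ for quantized symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

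\begin{abstract}
We consider the category $\CO$ for an arbitrary quantization $\sa$ of a conical symplectic singularity carrying a Hamiltonian $\BC^\times$-action with a single fixed point. We do not assume that there is a symplectic resolution, or that $\sa$ has finite global dimension. We prove that Soergel's Struktursatz holds in this generality: there is an exact functor $\CO\to\CH\mMod$ that is fully faithful on projectives, where $\CH$ is a self-injective algebra whose dimension does not depend on the quantization. We show that projective objects are Cohen--Macaulay $\sa$-modules, that $D^b(\CO)$ embeds in $D^b(\sa\mMod)$, and that $\CO$ is Auslander--Gorenstein. We also extend Duflo's theorem: every prime ideal of $\sa$ is the annihilator of a simple object of $\CO$.
\end{abstract}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Let $X$ be a conical symplectic singularity of dimension $2d$ and let $\sa$ be a filtered quantization of $\BC[X]$. Central reductions of enveloping algebras and of finite $W$-algebras are of this form. So are spherical rational Cherednik algebras, hypertoric enveloping algebras and quantizations of covers of nilpotent orbits. A Hamiltonian $\BC^\times$-action on $X$ fixing only the vertex determines a category $\CO$ of $\sa$-modules, cf.\ \cite{BLPW2}.

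\smallskip
For a semi-simple Lie algebra, Soergel \cite{So} recovered $\CO$ from its quotient by the modules of non-maximal Gelfand--Kirillov dimension. Ginzburg, Guay, Opdam and Rouquier \cite{GGOR} did the same for rational Cherednik algebras, where the quotient is a category of modules over a Hecke algebra. Such ``double centralizer'' theorems are also known for parabolic category $\CO$ \cite{St}, for $W$-algebras of type $\bf A$ \cite{BK}, for hypertoric varieties \cite{BLPW1} and for tensor product algebras \cite{We}. These results concern one family at a time, and the categories involved are highest weight categories. In general, $\sa$ has no triangular decomposition, $X$ has no symplectic resolution, and $\CO$ may have infinite global dimension.

We prove the double centralizer theorem for every $X$ and every quantization (Theorem \ref{double}). The quotient category is the category of modules over a self-injective algebra $\CH$ (Theorem \ref{irving}). The dimension of $\CH$ is given by an equivariant multiplicity of $X$, so it is the same for all quantizations (Theorem \ref{dimH}). For the nilpotent cone and for $(V\oplus V^*)/W$, the formula gives $|W|$, the dimension of the coinvariant algebra and of the Hecke algebra.

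\smallskip
Local cohomology takes the place of standard modules in our arguments. After recalling the formal properties of $\CO$ in \S\ref{secO}, we show in \S\ref{secloc} that the local cohomology of $\BC[X]$ along the attracting locus is concentrated in degree $d$. Its quantization plays the part of the semiregular bimodule. We use here the bigraded local duality of Herzog and Rahimi \cite{HR} and the noncommutative local cohomology of Artin and Zhang \cite{AZ}; what we need from both is proved below.

\smallskip
The central step is in \S\ref{secproj}. We identify quantized local cohomology with $\Ext$-groups out of projective objects of $\CO$, and deduce that these objects are Cohen--Macaulay $\sa$-modules of projective dimension $d$ (Theorem \ref{CM}). It follows that $\Ext$-groups in $\CO$ agree with those over $\sa$. This was known for Cherednik algebras \cite{Et} and, under conditions on the parameter, for symplectic resolutions \cite{BLPW2}. We then obtain the following estimate (Theorem \ref{range}), where $P(L)$ is the projective cover of a simple object $L$ and $\dim$ is Gelfand--Kirillov dimension:
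$$\Ext^i_\CO(M,P(L))\ne0\quad\Longrightarrow\quad 2(d-\dim M)\le i\le 2(d-\dim L).$$
The lower bound gives the double centralizer property and the upper bound gives self-injectivity. Together they show that $\CO$ is Auslander--Gorenstein; for Lie algebras, see \cite{Ma,KMM}. The idea of playing homological duality against naive duality is taken from \cite[\S4, \S5.1]{GGOR}. It was extended to symplectic resolutions by Losev \cite{Lo1}.

\smallskip
In \S\ref{secprim}, we show that every prime ideal of $\sa$ is the annihilator of a simple object of $\CO$. For enveloping algebras this is Duflo's theorem \cite{Du}. Ginzburg \cite{Gi} generalized it to algebras with suitable commutative subalgebras acting ad-nilpotently, which need not be available here.

\smallskip
In one respect our results are weaker than those of \cite{So} and \cite{GGOR}: we determine the dimension of $\CH$, but we do not give generators and relations for it. We also leave open whether $\CH$ is always a symmetric algebra.

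\section{Category $\CO$}\label{secO}

\subsection{Symplectic singularities}
\subsubsection{}
Let $X$ be an affine symplectic singularity of dimension $2d$. Thus, $X$ is normal and its smooth locus carries a symplectic form that extends to a regular form on any resolution. Put $R=\BC[X]$. We assume that $X$ is {\em conical}: $R$ is non-negatively graded, with $\BC$ in degree $0$, and the Poisson bracket is homogeneous of negative degree. We use the following facts.
\begin{itemize}
\item The ring $R$ is Gorenstein \cite[Proposition 1.3]{Be}.
\item The variety $X$ has finitely many symplectic leaves, every closed Poisson subvariety is a union of leaves, and the normalization of the closure of a leaf is a symplectic singularity \cite[Theorems 2.3 and 2.5]{Ka}.
\end{itemize}

\begin{hyp}\label{hyp1}
We are given a $\BC^\times$-action on $X$ that preserves the bracket, commutes with dilations, and fixes only the vertex.
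\end{hyp}

We write $R=\bigoplus_{k\in\BZ}R_k$ for the corresponding grading and call $k$ the {\em weight}. The words ``graded'' and ``homogeneous'' refer to the weight, while ``bigraded'' refers to both degree and weight.

Let $I_+=R\cdot R_{>0}$ and $I_-=R\cdot R_{<0}$, and let $X_+$ and $X_-$ be their zero sets. The intersection $X_+\cap X_-$ is the fixed locus. Hence, $\BC[X_+]$ is generated by elements of negative weight. It follows that a finitely generated graded $R$-module is supported on $X_+$ if and only if its weights are bounded above, and that its weight spaces are then finite dimensional.

\begin{lemma}\label{isotropic}
If $Z\subset X$ is a closed Poisson subvariety, then $\dim(Z\cap X_\pm)\le\frac12\dim Z$.
\end{lemma}

\begin{proof}
Let $Y$ be a component of $Z\cap X_+$ and let $Z^0\subset Z$ be the leaf containing its generic point. It is enough to show that the symplectic form $\omega$ of $Z^0$ restricts to zero on a dense open subset of $Y$.

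The form $\omega$ extends to a resolution of $\overline{Z^0}$ that is an isomorphism over $Z^0$. Restricting to the strict transform of $Y$, we obtain a regular $2$-form $\omega_Y$ on a $(\BC^\times)^2$-equivariant resolution $\tilde Y$ of $Y$.

For $N\gg0$, the grading of $\BC[Y]$ by $-N\cdot\text{weight}-\text{degree}$ is positive. The corresponding action contracts $Y$ to a point, so it contracts a dense open subset of $\tilde Y$ to a component of the fixed locus. At a point of that component, the cotangent space is non-negatively graded. By Taylor expansion, so is the space of regular forms on $\tilde Y$. Now, $\omega_Y$ has weight $0$ and positive degree, so it is negative for the new grading. Hence $\omega_Y=0$. The case of $X_-$ is symmetric.
\end{proof}

\subsubsection{}
Let $\sa$ be a quantization of $R$, that is, a non-negatively filtered algebra with an isomorphism of Poisson algebras $\gr\sa\simeq R$ preserving degrees. See \cite{Lo2} for their classification. We require the action of Hypothesis \ref{hyp1} to be Hamiltonian, in the following form.

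\begin{hyp}\label{hyp2}
There is $h\in\sa$ such that $\sa=\bigoplus_{k\in\BZ}\sa_k$, where $\sa_k=\{a\mid[h,a]=ka\}$. This grading is compatible with the filtration and induces the weight grading of $R$.
\end{hyp}

No further assumption on $\sa$ will be made. The hypotheses are preserved when $\sa$ is replaced by $\sa^\opp$ and when the weights are negated.

We put $\sa^+=\sa_{\ge0}$ and $R^+=R_{\ge0}$. The algebras $R_0$ and $R^+$ are finitely generated and each $R_k$ is finite over $R_0$. So, $\sa$, $\sa^+$ and $\sa_0$ are noetherian and each $\sa_k$ is finite over $\sa_0$.

Good filtrations of graded modules will always consist of graded subspaces, so that $\gr M$ is bigraded. For a finitely generated $\sa$-module $M$, we denote by $\dim M$ the dimension of the support of $\gr M$. Dimensions of vector spaces are written $\dim_\BC$.

\subsection{Graded modules}
\subsubsection{}
Let $\CO$ be the category of finitely generated $\sa$-modules in which each element is killed by $\sa_{\ge N}$ for some $N$. Let $\tCO$ be the category of finitely generated graded $\sa$-modules whose weights are bounded above. The latter condition means that $\gr M$ is supported on $X_+$. For example,
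$$Q_N=\sa/\sa\sa_{\ge N}$$
is in $\tCO$ for $N\ge1$, since $I_+^N$ kills $\gr Q_N$.

On a graded module $M$, let $\theta$ be the operator acting by $h-k$ on $M_k$. It is an endomorphism of the identity functor of the category of graded modules. If $M\in\tCO$, then $\theta$ satisfies a polynomial equation on $M$, because weight spaces are finite dimensional. We denote by $M^\alpha$ its generalized eigenspace for $\alpha\in\BC$. This gives a decomposition $\tCO=\bigoplus_\alpha\tCO^\alpha$.

The next statement is standard, cf.\ \cite[\S2]{GGOR} and \cite{BLPW2}.

\begin{prop}\label{basic}
Every $M\in\CO$ is the direct sum of its generalized $h$-eigenspaces $M_{[\alpha]}$. These are finite dimensional, and $M$ lifts to $\tCO$. The set $\Irr(\CO)$ of isomorphism classes of simple objects is finite and all objects have finite length.
\end{prop}

\begin{proof}
The module $M$ is a quotient of a finite sum of $Q_N$'s, which gives the claims on eigenspaces. The submodule $\bigoplus_kM_{[\alpha+k]}$, graded by $k$, is in $\tCO^\alpha$, and $M$ is a finite direct sum of such submodules.

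The top weight space $E$ of a simple object $L$ is a simple module over the finite dimensional algebra $\sa_0/\sum_{k>0}\sa_{-k}\sa_k=(Q_1)_0$, and $L$ is the unique simple quotient of $\sa\otimes_{\sa^+}E$. So, $\Irr(\CO)$ is finite. A finite sum of the exact functors $M\mapsto M_{[\alpha]}$ is therefore faithful, and the dimension of its value on $M$ bounds the length of $M$.
\end{proof}

We fix a graded lift of each $L\in\Irr(\CO)$.

\subsubsection{}
Given a graded vector space $M$ with finite dimensional weight spaces and weights bounded above, we put
$$\ch M=\sum_k(\dim_\BC M_k)z^k\in\BZ((z^{-1})).$$
For a non-zero $M\in\tCO$, we have $\ch M=\ch\gr M$. This series converges for $|z|>1$ to a rational function with a pole of order $\dim M$ at $z=1$.

\subsection{Two dualities}\label{dualities}
\subsubsection{}
Let $\CO_-$ be the category $\CO$ for the opposite weight grading. Let $\CO^r$ be the category of finitely generated right $\sa$-modules in which each element is killed by some $\sa_{\ge N}$. Objects of $\CO_-$ are supported on $X_-$ and those of $\CO^r$ on $X_+$.

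Taking graded duals is exact and preserves simplicity. It therefore defines an anti-equivalence $M\mapsto M^\vee$ from $\CO^r$ to $\CO_-$. Since dimensions can be read off from characters, we have $\dim M^\vee=\dim M$.

\subsubsection{}
For a finitely generated module $M$, there is a spectral sequence of a filtered complex leading from $\Ext^\bullet_R(\gr M,R)$ to $\gr\Ext^\bullet_\sa(M,\sa)$, see \cite{Bj}. As $R$ is Gorenstein, $\sa$ has injective dimension at most $2d$ on both sides. Hence,
$$D=R\Hom_\sa(-,\sa)[d]$$
is an anti-equivalence between the bounded derived categories of finitely generated left and right modules. Its inverse is given by the same formula and is also denoted by $D$. The same holds for graded modules.

We put $D^jM=\Ext_\sa^{d+j}(M,\sa)$. For $M\in\CO$, the spectral sequence shows that $D^jM\in\CO^r$ and that
\begin{equation}\label{Dbounds}
D^jM=0\ \text{ unless }\ d-\dim M\le j\le d,\qquad \dim D^jM\le d-j.
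\end{equation}
By Lemma \ref{isotropic}, we have $\dim M\le d$. In particular, $DM$ is concentrated in non-negative degrees.

\section{Local cohomology}\label{secloc}

\subsection{The commutative case}\label{comm}
Only Hypothesis \ref{hyp1} is used in \S\ref{comm}.

\subsubsection{}
Choose bihomogeneous generators $f_1,\ldots,f_p$ of $I_+$ of positive weights, and $g_1,\ldots,g_q$ of $I_-$ of negative weights. Let $S$ be the bigraded polynomial ring on these symbols. Since $R/(I_++I_-)$ is finite dimensional, $R$ is a finite $S$-module.

Let $F$ be a finitely generated bigraded $R$-module and $E$ a finite bigraded free resolution of $F$ over $S$. The two-variable Hilbert series of $F$ has the form
$$\frac{K_F(s,z)}{\prod(1-s^jz^k)},$$
where $K_F$ is a Laurent polynomial and $(j,k)$ runs over the degrees and weights of the variables of $S$. No variable has weight $0$, so we may put $s=1$. We obtain a rational function $\chi_F(z)$.

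\begin{prop}\label{commloc}
Let $F$ be as above.
\begin{itemize}
\item[(i)] Each $H^i_{I_+}(F)$ has finite dimensional weight spaces and weights bounded above, and $\sum_i(-1)^i\ch H^i_{I_+}(F)=\chi_F$.
\item[(ii)] We have $H^i_{I_+}(R)=0$ for $i\ne d$ and $H^i_{I_+}(F)=0$ for $i>d$. Moreover, $\dim X_+=d$.
\item[(iii)] Assume $F$ is supported on $X_-$. Then $H^i_{I_+}(F)=0$ for $i>\dim F$, and $\ch H^i_{I_+}(F)$ converges for $|z|>1$ to a rational function with a pole of order at most $i$ at $z=1$.
\end{itemize}
\end{prop}

\begin{proof}
The local cohomology of $S$ along $(f)$ is concentrated in degree $p$, where it is
$$U=(f_1\cdots f_p)^{-1}\BC[f_1^{-1},\ldots,f_p^{-1}]\otimes\BC[g_1,\ldots,g_q].$$
So, $R\Gamma_{I_+}(F)\simeq U\otimes_SE[-p]$. The $f_i^{-1}$ and the $g_j$ all have negative weights, and $(-1)^p\ch U$ is the expansion of $\prod(1-z^k)^{-1}$ in powers of $z^{-1}$. This proves (i).

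Up to a shift of weights, the graded dual of $U$ is $H^q_{(g)}(S)$. Hence, up to such a shift,
\begin{equation}\label{bidual}
H^i_{I_+}(F)^\vee\simeq H^{p+q-i}\bigl(R\Gamma_{(g)}R\Hom_S(F,S)\bigr).
\end{equation}
If $F$ is supported on $X_-$, the right hand side is $\Ext_S^{p+q-i}(F,S)$. This module is supported on $X_-$, has dimension at most $i$, and vanishes for $i>\dim F$. This proves (iii).

For $F=R$, the right hand side of \eqref{bidual} is $H^{2d-i}_{I_-}(\omega_R)$, where $\omega_R$ is the canonical module. The modules $R$ and $\omega_R$ are maximal Cohen--Macaulay, and $X_+$ and $X_-$ have codimension at least $d$ by Lemma \ref{isotropic}. The depth of $R$ along $I_+$ gives $H^i_{I_+}(R)=0$ for $i<d$. The depth of $\omega_R$ along $I_-$ gives the same vanishing for $i>d$. Local cohomology of $R$ is non-zero in the degree equal to the codimension, so $\dim X_+=d$. Finally, the vanishing of $H^i_{I_+}(F)$ for $i>d$ follows by descending induction on $i$, writing $F$ as a quotient of a free $R$-module.
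\end{proof}

\subsubsection{}\label{mult}
The Laurent polynomial $K_F$ vanishes at $(1,1)$ to order at least $p+q-\dim F$, see \cite[\S8.5]{MS}. So, for $\dim F\le n$, the limit
$$e_n(F)=\lim_{z\to1}(1-z)^n\chi_F(z)$$
exists. It is additive, insensitive to grading shifts, and zero if $\dim F<n$. It therefore depends only on the $n$-dimensional support cycle of $F$. We put $e(X)=e_{2d}(R)$. This is the equivariant multiplicity of $X$ at the vertex.

\begin{lemma}\label{positive}
We have $(-1)^de(X)>0$.
\end{lemma}

\begin{proof}
By Proposition \ref{commloc}, $(-1)^d\chi_R=\ch H^d_{I_+}(R)$. It suffices to find constants $c,C>0$ and, for each $n$, at least $cn^{2d}$ linearly independent homogeneous elements of $H^d_{I_+}(R)$ with weights in $[-Cn,Cn]$.

Let $Y$ be a $d$-dimensional component of $X_+$. By homogeneous prime avoidance, there is a regular sequence $a_1,\ldots,a_d$ of homogeneous elements of positive weights. Then $H^d_{I_+}(R)$ is the $I_+$-torsion submodule of $H^d_{(a)}(R)$. As $Y$ is a component of the zero set of $(a)$, there are an integer $l$ and a homogeneous $b\in R$, not vanishing on $Y$, such that $bI_+^l\subset(a)$. Fix also $d$ homogeneous elements of $R$ that are algebraically independent on $Y$.

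Consider the classes
$$\frac{b^{dn}\,y}{a_1^{n_1}\cdots a_d^{n_d}}\in H^d_{(a)}(R),\qquad 1\le n_i\le n,$$
where $y$ is a product of at most $n$ of the fixed elements, with repetitions allowed. They are killed by $I_+^{ldn}$. The filtration of $H^d_{(a)}(R)$ by annihilators of powers of $(a)$ has an associated graded module that is free over $R/(a)$ on the fractions $a_1^{-n_1}\cdots a_d^{-n_d}$. The elements $b^{dn}y$ are linearly independent on $Y$, hence in $R/(a)$. So, our classes are linearly independent, as required.
\end{proof}

\subsection{Quantization}
For a graded $\sa$-module $M$, we define graded vector spaces
$$H^i_+(M)=\varinjlim_N\ \Ext^i_{\sa^+}(\sa^+/\sa_{\ge N},M).$$

\begin{prop}\label{quantloc}
Let $M$ be a finitely generated graded $\sa$-module.
\begin{itemize}
\item[(i)] If $M\in\tCO$, then $H^0_+(M)=M$ and $H^i_+(M)=0$ for $i>0$.
\item[(ii)] We have $\ch H^i_+(M)\le\ch H^i_{I_+}(\gr M)$ coefficientwise, and
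$$\sum_i(-1)^i\ch H^i_+(M)=\chi_{\gr M}.$$
\end{itemize}
In particular, $H^i_+(M)=0$ for $i>d$ and $H^i_+(\sa)=0$ for $i\ne d$.
\end{prop}

\begin{proof}
The $\sa^+$-module $\sa_{\ge N}$ has a graded free resolution with all generators of weight at least $N$. So, $\Ext^\bullet_{\sa^+}(\sa_{\ge N},M)_k=0$ as soon as $M_{\ge N+k}=0$. This gives (i).

Put $F=\gr M$ and fix $k$. As a complex of $R^+$-modules, $R\Gamma_{I_+}(F)$ is the local cohomology of $F$ along the ideal $R_{>0}$. A power of that ideal kills $R^+/R_{\ge N}$, so
$$R\Hom_{R^+}(R^+/R_{\ge N},F)\simeq R\Hom_{R^+}(R^+/R_{\ge N},R\Gamma_{I_+}F).$$
By Proposition \ref{commloc}(i), the argument used for (i) applies to each of the finitely many cohomology modules of $R\Gamma_{I_+}F$. So, for $N\gg0$, the canonical maps
\begin{equation}\label{stable}
\Ext^i_{R^+}(R^+/R_{\ge N},F)_k\to H^i_{I_+}(F)_k
\end{equation}
are isomorphisms for all $i$ at once.

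We have $\gr(\sa^+/\sa_{\ge N})=R^+/R_{\ge N}$. Take a resolution of $\sa^+/\sa_{\ge N}$ by finitely generated filtered graded free modules that remains exact after applying $\gr$. Applying $\Hom_{\sa^+}(-,M)_k$, we get a filtered complex whose filtration is exhaustive and bounded below on each term. Its spectral sequence starts with the left hand sides of \eqref{stable} and converges to $\Ext^\bullet_{\sa^+}(\sa^+/\sa_{\ge N},M)_k$. For $N\gg0$, the transition maps are isomorphisms on the first page, hence on the abutment. We thus have a spectral sequence from the finite dimensional space $H^\bullet_{I_+}(F)_k$ to $H^\bullet_+(M)_k$, and (ii) follows.
\end{proof}

\section{Projectives and Duality}\label{secproj}

\subsection{The Cohen--Macaulay property}
\subsubsection{}
We consider the derived version of $Q_N$:
$$K_N=\sa\otimes^L_{\sa^+}(\sa^+/\sa_{\ge N}).$$
It is concentrated in non-positive cohomological degrees, and we write $H_j=H^{-j}$. We have $H_0(K_N)=Q_N$ and
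\begin{equation}\label{limK}
H^i_+(M)=\varinjlim_N\ \Ext^i_\sa(K_N,M).
\end{equation}
Each $H_j(K_N)$ is in $\tCO$. Indeed, it has a good filtration whose associated graded module is a subquotient of $\Tor_j^{R^+}(R,R^+/R_{\ge N})$, and $R_{\ge N}$ kills that module.

\begin{lemma}\label{stabilize}
Given $\alpha$ and $j$, the map $H_j(K_{N+1})^\alpha\to H_j(K_N)^\alpha$ is an isomorphism for $N\gg0$.
\end{lemma}

\begin{proof}
There is a distinguished triangle $C_N\to K_{N+1}\to K_N\to$, where $C_N=\sa\otimes^L_{\sa^+}\sa_N$ and $\sa^+$ acts on $\sa_N$ through $\sa_0$. Resolve $\sa_N$ by finitely generated free $\sa_0$-modules placed in weight $N$. We find that the composition factors of $H_j(C_N)$ are among those of $H_0(K_1),\ldots,H_j(K_1)$, with weights raised by $N$. Raising weights by $N$ lowers the eigenvalues of $\theta$ by $N$. So, $H_j(C_N)^\alpha=H_{j-1}(C_N)^\alpha=0$ for $N\gg0$.
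\end{proof}

Let $P^\alpha=Q_N^\alpha$, for $N\gg0$. Weight-preserving morphisms from $P^\alpha$ to an object $M$ of $\tCO^\alpha$ correspond to elements of $M_0$. Thus, $P^\alpha$ represents the exact functor $M\mapsto M_{[\alpha]}$ on $\CO$. It follows that every $L\in\Irr(\CO)$ has a projective cover $P(L)$ and that
\begin{equation}\label{decomp}
P^\alpha\simeq\bigoplus_{L\in\Irr(\CO)}(\dim_\BC L_{[\alpha]})\cdot P(L).
\end{equation}
We grade $P(L)$ so that $P(L)\to L$ preserves weights.

\begin{thm}\label{CM}
Let $M$ be a finitely generated graded $\sa$-module. For every $i$, there is an isomorphism of graded vector spaces
\begin{equation}\label{mainiso}
H^i_+(M)\simeq\bigoplus_{\alpha\in\BC}\Ext^i_\sa(P^\alpha,M).
\end{equation}
Every non-zero projective object $P$ of $\CO$ has projective dimension $d$ over $\sa$, and $\Ext^i_\sa(P,\sa)=0$ for $i\ne d$.
\end{thm}

\begin{proof}
Fix an integer $J>2d$. The truncation $\tau_{\ge-J}K_N$ is a bounded complex with cohomology in $\tCO$. A polynomial in $\theta$ therefore kills it in the derived category of graded modules, and it is a finite direct sum of generalized eigenspaces for $\theta$. The transition maps respect these decompositions. By Lemma \ref{stabilize}, the summand for $\alpha$ is independent of $N\gg0$. We call it $K^\alpha$.

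Truncation does not change $\Ext^i_\sa(K_N,M)$ for $i\le J$. So, \eqref{limK} gives
\begin{equation}\label{truncated}
H^i_+(M)\simeq\bigoplus_\alpha\Ext^i_\sa(K^\alpha,M)\qquad\text{for }i\le J.
\end{equation}

Take $M=\sa$. By Proposition \ref{quantloc}, the only possible cohomology of $DK^\alpha$ in degrees at most $J-d$ is a module $T$ in degree $0$. It lies in $\CO^r$ by \S\ref{dualities}. We have a distinguished triangle $T\to DK^\alpha\to C\to$, with $C$ concentrated in degrees greater than $J-d$. Dualizing gives a distinguished triangle
$$DC\to K^\alpha\to DT\to.$$
Since $\sa$ has injective dimension at most $2d$, the complex $DC$ is concentrated in degrees less than $2d-J$. By \eqref{Dbounds} for right modules, $DT$ is concentrated in non-negative degrees. Hence,
$$H_j(K^\alpha)=0\qquad\text{for }0<j\le J-2d.$$

For $j\le J$, the module $H_j(K^\alpha)$ is the stable value of $H_j(K_N)^\alpha$, which does not depend on $J$. As $J$ is arbitrary, these stable values vanish for all $j>0$. So, $K^\alpha\simeq P^\alpha$ for every $J$, and \eqref{truncated} becomes \eqref{mainiso}.

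By \eqref{decomp}, \eqref{mainiso} and Proposition \ref{quantloc}, we have $\Ext^i_\sa(P,\sa)=0$ for $i\ne d$, and $\Ext^i_\sa(P,M)=0$ for $i>d$ and all finitely generated graded $M$. Taking for $M$ a syzygy of $P$, we see that the projective dimension of $P$ is at most $d$. It equals $d$ because $DP\ne0$.
\end{proof}

\begin{cor}\label{full}
The canonical functor $D^b(\CO)\to D^b(\sa\mMod)$ is fully faithful. The functor $(-)^\vee\circ D$ is an equivalence $D^b(\CO)\iso D^b(\CO_-)$.
\end{cor}

\begin{proof}
By \eqref{mainiso} and Proposition \ref{quantloc}(i), we have $\Ext^i_\sa(P,M)=0$ for $P$ projective in $\CO$, $M\in\CO$ and $i>0$. This proves the first claim. It holds for $\CO^r$ as well, and the second claim follows from \S\ref{dualities}.
\end{proof}

\subsubsection{}
If $L\in\tCO^\beta$, then $P^{\beta+k}$ contains $\dim_\BC L_k$ copies of $P(L)$, with weights lowered by $k$. Taking characters in \eqref{mainiso}, we obtain
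\begin{equation}\label{char}
\ch H^i_+(M)=\sum_{L\in\Irr(\CO)}\ch L\cdot\ch\Ext^i_\sa(P(L),M)
\end{equation}
for every finitely generated graded $\sa$-module $M$.

\subsection{Vanishing of $\Ext$-groups}
For $L\in\Irr(\CO)$, we put $T(L)=DP(L)$. By Theorem \ref{CM}, this is an object of $\CO^r$. These modules replace the tilting modules of a highest weight category.

\begin{prop}\label{opposite}
Let $L\in\Irr(\CO)$.
\begin{itemize}
\item[(i)] If $N\in\CO_-$ and $\Ext^i_\sa(P(L),N)\ne0$, then $\dim L\le i\le\dim N$.
\item[(ii)] If $M\in\CO^r$ and $\Ext^i_{\sa^\opp}(T(L),M)\ne0$, then
$$d-\dim M\le i\le d-\dim L.$$
\end{itemize}
\end{prop}

\begin{proof}
In (i), choose a grading of $N$. By \eqref{char} and Proposition \ref{quantloc}(ii), there is an integer $k$ such that $z^k\ch L\le\ch H^i_{I_+}(\gr N)$ coefficientwise. By Proposition \ref{commloc}(iii), we have $i\le\dim N$. Comparing the two series as $z$ decreases to $1$, we get $\dim L\le i$.

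Since $P(L)$ has finite projective dimension over $\sa$, we have
$$R\Hom_{\sa^\opp}(T(L),M)\simeq M\otimes^L_\sa P(L)[-d].$$
So, $\Ext^i_{\sa^\opp}(T(L),M)\simeq\Tor^\sa_{d-i}(M,P(L))$. The graded dual of this space is $\Ext^{d-i}_\sa(P(L),M^\vee)$, and (ii) follows from (i).
\end{proof}

\begin{thm}\label{range}
Let $L\in\Irr(\CO)$ and $M\in\CO$. If $\Ext^i_\CO(M,P(L))\ne0$, then
$$2(d-\dim M)\le i\le2(d-\dim L).$$
\end{thm}

\begin{proof}
By Corollary \ref{full} and duality, $\Ext^i_\CO(M,P(L))\simeq\Hom(T(L),DM[i])$. If this is non-zero, then $\Ext^a_{\sa^\opp}(T(L),D^bM)\ne0$ for some $a,b$ with $a+b=i$. From \eqref{Dbounds} and Proposition \ref{opposite}(ii), we get
$$d-\dim M\le b\le d-\dim D^bM\le a\le d-\dim L.$$
Both $a$ and $b$ thus lie between $d-\dim M$ and $d-\dim L$.
\end{proof}

\begin{cor}\label{auslander}
The category $\CO$ is Auslander--Gorenstein. That is, projective objects have finite injective dimension, injective objects have finite projective dimension, and the $i$-th term of a minimal injective resolution of a projective object has projective dimension at most $i$.
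\end{cor}

\begin{proof}
The injective dimension of $P(L)$ is at most $2(d-\dim L)$. Apply this to right modules with the opposite grading, and take graded duals. We find that the injective hull $I(L)$ of $L$ has projective dimension at most $2(d-\dim L)$. If $I(L)$ occurs in the $i$-th term of a minimal injective resolution of a projective $P$, then $\Ext^i_\CO(L,P)\ne0$, so $2(d-\dim L)\le i$.
\end{proof}

\section{Hecke algebras via multiplicities}\label{secH}

\subsection{The functor $\kz$}
\subsubsection{}
Fix homogeneous elements $y_1,\ldots,y_d\in R$, of negative weights $-w_1,\ldots,-w_d$, that restrict to a system of parameters of $\BC[X_+]$. For $M\in\CO$, let $r(M)$ be the rank of $\gr M$ over $\BC[y_1,\ldots,y_d]$. Thus,
\begin{equation}\label{rank}
r(M)=\lim_{z\to1}\ \ch M\cdot\prod_{i=1}^d(1-z^{-w_i}).
\end{equation}
The function $r$ is additive, and $r(M)>0$ if and only if $\dim M=d$. We define $r$ on $\CO^r$ in the same way.

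\begin{lemma}\label{rankD}
We have $r(D^0M)=r(M)$ for $M\in\CO$.
\end{lemma}

\begin{proof}
The local ring of $X$ at the generic point of a $d$-dimensional component of $X_+$ is Gorenstein of dimension $d$. At that point, $\Ext^j_R(\gr M,R)$ vanishes for $j\ne d$, and for $j=d$ it has the same length as $\gr M$. By the spectral sequence of \S\ref{dualities}, the modules $\gr D^0M$ and $\gr M$ have the same $d$-dimensional support cycle.
\end{proof}

\subsubsection{}
Let $\CO\tor$ be the Serre subcategory of objects of dimension less than $d$. Keeping the notation of \cite{GGOR}, we put
$$P_\kz=\bigoplus_{L\in\Irr(\CO)}r(L)\cdot P(L),\qquad\CH=(\End_\CO P_\kz)^\opp,$$
$$\kz=\Hom_\CO(P_\kz,-):\CO\to\CH\mMod.$$
The functor $\kz$ is exact, satisfies $\dim_\BC\kz(M)=r(M)$, and induces an equivalence $\CO/\CO\tor\iso\CH\mMod$. Another choice of the $y_i$ replaces $\CH$ by a Morita equivalent algebra.

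\subsection{Main results}

\begin{thm}[{\bf Double centralizer theorem}]\label{double}
For $P$ projective in $\CO$ and $M\in\CO$, the functor $\kz$ induces an isomorphism
$$\Hom_\CO(M,P)\iso\Hom_\CH(\kz(M),\kz(P)).$$
If $P$ is a progenerator, then $\CO\simeq(\End_\CH\kz(P))^\opp\mMod$.
\end{thm}

\begin{proof}
By Theorem \ref{range}, we have $\Hom_\CO(N,P)=\Ext^1_\CO(N,P)=0$ for all $N\in\CO\tor$. So, $P$ has no non-zero subobject in $\CO\tor$, and every morphism $M'\to P$ with $M'\subset M$ and $M/M'\in\CO\tor$ extends uniquely to $M$. By the definition of morphisms in $\CO/\CO\tor$, this is the first claim. The second follows by taking $M=P$.
\end{proof}

\begin{cor}
The centers of $\CO$ and of $\CH$ are isomorphic. In particular, $\kz$ matches their blocks bijectively.
\end{cor}

\begin{proof}
Let $P$ be a progenerator. The algebras $\CH$ and $\End_\CO P$ act faithfully on $\kz(P)$, and each is the full centralizer of the other. One direction is Theorem \ref{double}, and the other holds because $P_\kz$ is projective. Both centers are therefore the algebra of bimodule endomorphisms of $\kz(P)$.
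\end{proof}

The next result extends a theorem of Irving \cite{Ir} and its Cherednik analogue \cite[\S5.4.3]{GGOR}.

\begin{thm}\label{irving}
The algebra $\CH$ is self-injective. For $L\in\Irr(\CO)$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\dim L=d$;
\item[(b)] $P(L)$ is injective;
\item[(c)] $I(L)$ is projective;
\item[(d)] $L$ embeds in a projective object.
\end{itemize}
\end{thm}

\begin{proof}
The upper bound in Theorem \ref{range} gives (a)$\Rightarrow$(b), and the lower bound gives (d)$\Rightarrow$(a). Clearly, (c)$\Rightarrow$(d).

It follows that taking the socle of $P(L)$ defines an injection from the finite set of $d$-dimensional simple objects to itself. This map is a bijection, which gives (a)$\Rightarrow$(c). If $P(L)$ is injective, its socle is simple of dimension $d$, so it is also the socle of some $P(L')$ with $\dim L'=d$. Then $P(L)\simeq P(L')$, which gives (b)$\Rightarrow$(a).

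A quotient functor sends an injective object with no torsion subobject to an injective object. So, $\CH=\kz(P_\kz)$ is an injective $\CH$-module.
\end{proof}

\begin{thm}\label{dimH}
For every quantization $\sa$ satisfying Hypothesis \ref{hyp2}, we have
$$\dim_\BC\CH=(-1)^d\,(w_1\cdots w_d)^2\,e(X).$$
In particular, $\CO$ always contains a module of dimension $d$.
\end{thm}

\begin{proof}
By Proposition \ref{quantloc} and \eqref{char},
$$(-1)^d\chi_R=\ch H^d_+(\sa)=\sum_L\ch L\cdot\ch T(L).$$
Multiply by $\prod_i(1-z^{-w_i})^2$ and let $z$ tend to $1$. Using \eqref{rank} and Lemma \ref{rankD}, we get
$$(-1)^d(w_1\cdots w_d)^2e(X)=\sum_Lr(L)\,r(P(L))=r(P_\kz)=\dim_\BC\CH.$$
This number is positive by Lemma \ref{positive}.
\end{proof}

\subsection{Examples}
\subsubsection{}
Let $X=(V\oplus V^*)/W$, for a complex reflection group $W$, with weights $\pm1$ on the two summands. The ring $\BC[X_+]$ is a polynomial ring on basic invariants, so we can take $w_1\cdots w_d=|W|$. Molien's formula gives $e(X)=(-1)^d/|W|$. Hence, $\dim_\BC\CH=|W|$ for spherical rational Cherednik algebras, in agreement with \cite[\S5.4]{GGOR}.

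\subsubsection{}
Let $X$ be the nilpotent cone of a semi-simple Lie algebra with Weyl group $W$, and let $\BC^\times$ act through a regular dominant cocharacter $\nu$. Then $X_+$ is a maximal nilpotent subalgebra, and we take for the $w_i$ the numbers $\langle\beta,\nu\rangle$ with $\beta$ a positive root. We have $\chi_R=|W|\prod_\beta(1-z^{\langle\beta,\nu\rangle})^{-1}$, where $\beta$ now runs over all roots. Again $\dim_\BC\CH=|W|$, for every central character.

\subsubsection{}
A regular cocharacter fixes no non-zero nilpotent element. So, Hypothesis \ref{hyp1} holds for the affinization of any connected cover of any nilpotent orbit. Many of these varieties have no symplectic resolution. For instance, the universal cover of the minimal orbit of $\mathfrak{sp}_{2d}$, $d\ge2$, gives $\BC^{2d}$, and the orbit itself gives $X=\BC^{2d}/\{\pm1\}$. On the latter, take weights $\pm1$ and let the $y_i$ be squares of coordinates. Then $e(X)=(-1)^d/2$ and $\dim_\BC\CH=2^{2d-1}$. This is accounted for by the two halves of the oscillator representation, each of rank $2^{d-1}$.

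\section{Relation to primitive ideals}\label{secprim}

Let $J$ be a proper two-sided ideal of $\sa$. It is graded, because the grading is inner. The ideal $\gr J$ is Poisson, so its zero set is a union of leaves and $\dim\sa/J$ is even. By Lemma \ref{isotropic},
\begin{equation}\label{half}
\dim M\le\tfrac12\dim\sa/J
\end{equation}
for every $M$ in $\CO$, $\CO_-$ or $\CO^r$ that is killed by $J$.

\begin{thm}[{\bf Generalized Duflo theorem}]\label{duflo}
Let $J$ be a prime ideal of $\sa$. There is $L\in\Irr(\CO)$ with annihilator $J$ and with $\dim L=\frac12\dim\sa/J$.
\end{thm}

\begin{proof}
Replacing $\sa$ by $\sa^\opp$, it is enough to find such a module in $\CO^r$. Put $B=\sa/J$ and $2m=\dim B$.

Let $Z$ be a $2m$-dimensional component of the support of $\gr B$. It is the closure of a leaf. Its normalization $\tilde Z$ is a conical symplectic singularity satisfying Hypothesis \ref{hyp1}, so $(-1)^me(\tilde Z)>0$ by Lemma \ref{positive}. By \S\ref{mult}, the number $e_{2m}(\gr B)$ is a combination of the $e(\tilde Z)$ with positive coefficients. Hence, $\chi_{\gr B}$ has a pole of order $2m$ at $z=1$.

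Put $M^i(L)=\Ext^i_\sa(P(L),B)$. This is a finitely generated graded right $B$-module. Its weights are bounded above by \eqref{mainiso}, so it is in $\CO^r$. By Proposition \ref{quantloc} and \eqref{char},
$$\chi_{\gr B}=\sum_{i,L}(-1)^i\ch L\cdot\ch M^i(L).$$
Therefore, there are $L$ and $i$ with $M^i(L)\ne0$ and
\begin{equation}\label{sum}
\dim L+\dim M^i(L)\ge2m.
\end{equation}

We claim that $\dim L\le m$. Let $j$ be maximal with $M^j(L)\ne0$, and put $N=M^j(L)^\vee$. This is a left $B$-module in $\CO_-$. Since $P(L)$ has finite projective dimension over $\sa$, we have
$$R\Hom_\sa(P(L),N)\simeq R\Hom_\sa(P(L),B)\otimes^L_BN.$$
So, $\Ext^j_\sa(P(L),N)\simeq M^j(L)\otimes_BN$. This space is non-zero, because the evaluation pairing factors through it. Proposition \ref{opposite}(i) and \eqref{half} give $\dim L\le\dim N\le m$, as claimed.

By \eqref{sum} and \eqref{half}, the module $M^i(L)$ has a composition factor of dimension $m$. Let $J'\supset J$ be its annihilator. By \eqref{half}, $\dim\sa/J'\ge2m$. A proper quotient of a prime noetherian algebra of finite Gelfand--Kirillov dimension has smaller dimension \cite[Proposition 3.15]{KL}. Hence, $J'=J$.
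\end{proof}

\begin{cor}
The category $\CO$ is semi-simple if and only if $\CH$ is semi-simple. In that case, $\sa$ is a simple algebra.
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{double} and the definition of $\CH$. If $\CO$ is semi-simple, all its simple objects have dimension $d$, by Theorem \ref{irving}. By Theorem \ref{duflo}, every maximal ideal $J$ then satisfies $\dim\sa/J=2d$. Since $R$ is a domain, $J=0$.
\end{proof}

\end{document}
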